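\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath, amssymb, mathtools, fullpage, enumerate}

\title{On the $\mu$-invariant of elliptic curves over imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Qp}{\QQ_p}
\newcommand{\EE}{\mathbf{E}}
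\newcommand{\N}{\mathrm{N}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\mmu}{\boldsymbol{\mu}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\numberwithin{equation}{subsection}

\begin{document}

\begin{abstract}
In this paper we show that the $p$-adic $L$-functions of a modular elliptic curve over an imaginary quadratic field have $\mu$-invariant zero at all but finitely many split primes. The result covers the $\Zp$-extension unramified outside one prime above $p$, the $\Zp^2$-extension, and the signed $L$-functions of the former at supersingular primes. Nothing is assumed about the class number of the field, or about the conductor and the rank of the curve.
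\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
In this paper we establish, for all but finitely many split primes, the analogue of Greenberg's analytic $\mu=0$ conjecture for the split prime $\Zp$-extension and the $\Zp^2$-extension of an imaginary quadratic field $K$. For these primes this carries the theorem of Gillard and Schneps over from elliptic curves with complex multiplication by $K$ to all other modular elliptic curves over $K$.

The vanishing of $\mu$ means that a $p$-adic $L$-function is non-zero modulo $p$. It is the hypothesis under which Iwasawa invariants and main conjectures are transported along congruences, as in \cite{GV}. For characters it is due to Ferrero and Washington \cite{FW} over $\QQ$, and to Gillard \cite{Gi} and Schneps \cite{Sch} for the split prime extension of $K$. For elliptic curves over $\QQ$ it was conjectured by Greenberg \cite{Gr}. Chakravarthy \cite{Ch} obtained $\mu\le1$ for large $p$, He and Yan \cite{HY} treated $p=2,3$, and Geng and Zhai \cite{GZ} have recently proved $\mu=0$ for all large $p$. Pa\c{s}ol and \c{T}urca\c{s} \cite{PT} give an averaged version of this for classical newforms of weight two.

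Over $K$ the best result for cusp forms which we know is that of Kwon \cite{Kw}. It says that, for certain Bianchi forms and a positive proportion of the ordinary primes, $\mu$ vanishes on \emph{some} tame components of the $p$-adic $L$-function. It does not single out the trivial component, which is the one belonging to the curve itself.

To state our result we need some notation (see Section \ref{sec:padic-L} for details). Let $E/K$ be an elliptic curve which is \emph{modular}, in the sense that its $L$-function is that of a cuspidal automorphic representation of $\GL_2$ over $K$ of weight two. For curves without complex multiplication by $K$, modularity is proved in \cite{CN} if $X_0(15)(K)$ is finite, and in the preprint \cite{OAI} for every $K$. Let $p=\fp\bar\fp$ be split in $K$. We write $\Gamma_\fp$ for the Galois group of the $\Zp$-extension of $K$ unramified outside $\fp$, and $\Gamma_K$ for that of the $\Zp^2$-extension. Modular symbols, divided by a period which does not depend on $p$, define
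\[
L_\fp\in\Zp[[\Gamma_\fp]],\qquad L_\fp^{\pm}\in\Zp[[\Gamma_\fp]],\qquad L_p\in\Zp[[\Gamma_K]]
\]
if $E$ is respectively ordinary at $\fp$, supersingular at $\fp$, or ordinary at both $\fp$ and $\bar\fp$.

\begin{theorem*}[see Theorem \ref{thm:main}]
For all but finitely many split primes $p=\fp\bar\fp$ the following holds.
\begin{enumerate}[\rm(1)]
\item If $E$ is ordinary at $\fp$, then $\mu(L_\fp)=0$ and $\lambda(L_\fp)<\exp(p^{0.999})$.
\item If $E$ is supersingular at $\fp$, then $\mu(L_\fp^+)=\mu(L_\fp^-)=0$.
\item If $E$ is ordinary at $\fp$ and $\bar\fp$, then $\mu(L_p)=0$, and the specialization of $L_p$ has $\mu$-invariant zero for all but finitely many $\Zp$-extensions of $K$.
\end{enumerate}
\end{theorem*}

If $E$ comes from $\QQ$, part (3) can also be approached through the cyclotomic line and \cite{GZ}. Parts (1) and (2) seem to be new even then.

The proof is archimedean. The coefficients of the Mazur--Tate element of level $\fp^n$ are integers, and if $\mu>0$ they are all congruent modulo $p$. For $n$ a little smaller than $p$, a second moment shows that most of them are much smaller than $p$, so that most of them would be equal. This is incompatible with their correlation with a test function whose fourth moment we control.

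This comparison of three moments, the choice of the level, and the pigeonhole bound for ranks in Proposition \ref{prop:rank} appear over $\QQ$ in \cite{GZ}; see also \cite[\S4]{PT}. The saving in the second moment comes from the inequality of Elliott, Moreno and Shahidi \cite{EMS}, used along lattices as by Holowinsky \cite{Ho} and Blomer and Michel \cite{BM}; for Galois orbits of twists see \cite{BBMM}. The correlation is a first moment in the manner of Rohrlich \cite{Ro}. In our situation the frequencies are ideals of $K$, the lattices have rank four, and one has to control approximate $K$-linear relations between $p$-adic roots of unity. We prove all the estimates needed, and use neither a sieve theorem nor the Sato--Tate law.

Some questions remain open. We say nothing about the finitely many small primes or about inert primes, and we cannot decide whether the cyclotomic extension is among the exceptions in (3). The theorem is about $p$-adic $L$-functions; to pass to Selmer groups one needs a divisibility in the main conjecture over $K$, which we do not address.

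\section{Notations and set up}
\subsection{The cusp form}\label{sec:form}
Let $K\subset\CC$ be an imaginary quadratic field with ring of integers $\cO$, class number $h$ and adele ring $\bA$. We write $\N$ for the norm, $\tau(\fn)$ for the number of divisors of an integral ideal, and $(y)$ for the ideal of an idele $y$. The letter $\fl$ denotes a prime ideal. As the different is principal, there is a character $\psi$ of $\bA/K$ which is unramified at all finite places. Put $\bd(y):=\mat y001$ and $\bn(x):=\mat1x01$.

We fix a cuspidal automorphic representation $\pi$ of $\GL_2(\bA)$ of weight two, with trivial central character and conductor $\fN$. Write $L(s,\pi)=\sum\lambda(\fn)\N\fn^{-s}$ and
\[
a(\fn):=\lambda(\fn)\N\fn^{1/2},\qquad b(\fn):=\lambda(\fn)\N\fn^{-1/2}.
\]
These functions are zero on non-integral ideals. \emph{We assume that all $a(\fn)$ lie in $\ZZ$.} One has
\begin{equation}\label{eq:ramanujan}
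|\lambda(\fn)|\le\tau(\fn).
\end{equation}
For elliptic curves this is Hasse's theorem. In general it holds because $\pi$ is tempered at all finite places \cite[Theorem 1.0.2]{ACC}. Implied constants may depend on $K$, on $\pi$, and on an arbitrarily small $\varepsilon>0$, but never on $p$.

A smooth vector $\phi'\in\pi$ which is new at all finite places has an expansion
\begin{equation}\label{eq:fourier}
\phi'(\bn(x)\bd(y))=\sum_{k\in K^\times}b(k(y))\,W'(ky_\infty)\,\psi(kx),
\end{equation}
with $W'$ in the Kirillov model of $\pi_\infty$. The vectors of minimal $\mathrm U(2)$-type are the three components of a harmonic $1$-form. We let $\phi$ be the vertical component (see \cite{CW}). It is fixed by the diagonal torus of $\mathrm U(2)$, and $\mat0110\in\mathrm U(2)$ acts on it by a sign. Its Kirillov function is $W(z)=c_1|z|^2K_0(c_2|z|)$ with $c_2>0$, and we normalize it by $\int_0^\infty W(t)\,dt/t=1$.

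\subsection{Sums of Hecke eigenvalues}
Fix a non-zero smooth function $W_0:\RR_{>0}\to[0,1]$ with compact support in $(1,2)$. For $X\ge1$ let $B_X:=\{k\in\cO\mid X\le\N k<4X\}$.

\begin{lemma}\label{lem:sums}
\begin{enumerate}[\rm(i)]
\item For integral $\fv$ and $X>0$, the sum of $b(\fv\fm)^2$ over the integral $\fm$ with $X\le\N\fm\le4X$ is $\ll\N\fv^{-2/3}$.
\item For $\cA\subset B_X$ one has $\sum_{k\in\cA}\tau(k)^2/\N k\ll(|\cA|/X)^{1/2}(\log4X)^8$.
\item Let $Y\ge2$. The sum of $b(k)^2W_0(|k|/t)$ over the $k\in\cO$ without prime factor of norm $\le Y$ tends, as $t\to\infty$, to a limit which is $\gg(\log Y)^{-4}$.
\item One has $\sum_{\N\fl\le z}(|\lambda(\fl)|^{3/2}-1)/\N\fl\le-\frac1{36}\log\log z+O(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use that $L(s,\pi\times\pi\otimes\xi)$, for a character $\xi$ of the class group, is holomorphic on $\Re s\ge1$, except for a simple pole at $s=1$ if $\pi\otimes\xi\cong\pi$ \cite{JS}. This gives (i) for $\fv=\cO$. In general, splitting off the part of $\fm$ which divides a power of $\fv$ bounds the sum by a constant times
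\[
\sum_{\fe\mid\fv^\infty}\tau(\fv\fe)^2/\N(\fv\fe)\ll\N\fv^{-1+\varepsilon}.
\]
Part (ii) follows from Cauchy--Schwarz and $\sum_{\N\fn\le 4X}\tau(\fn)^4\ll X(\log4X)^{15}$.

For (iii) let $D(s,\xi):=\sum\lambda(\fn)^2\xi(\fn)\N\fn^{-s}$, summed over the $\fn$ without prime factor of norm $\le Y$. It is holomorphic on $\Re s\ge1$ unless $\pi\otimes\xi\cong\pi$, and in that case it equals $D(s,1)$. Averaging over $\xi$ and applying the Wiener--Ikehara theorem shows that the limit exists and is a fixed positive multiple of the residue of $D(s,1)$. This residue is a positive constant times $\prod_{\N\fl\le Y}(\sum_eb(\fl^e)^2)^{-1}$, which is $\gg(\log Y)^{-4}$ by \eqref{eq:ramanujan}.

For (iv) let $|x|\le2$ and $y=x^2-1$. Then $|x|=1+y/2-(|x|-1)^2/2\le1+y/2-y^2/18$, as in \cite{EMS}, and therefore
\[
|x|^{3/2}\le(|x|+x^2)/2\le1+3y/4-y^2/36.
\]
For $\fl\nmid\fN$ the number $y_\fl=\lambda(\fl)^2-1$ is the eigenvalue of the self-dual representation $\Ad\pi$ of $\GL_3$ \cite{GJ}. At $s=1$ the function $L(s,\Ad\pi)$ is finite and non-zero, and $L(s,\Ad\pi\times\Ad\pi)$ has a pole. As the $y_\fl$ are bounded, this gives $\sum_{\N\fl\le z}y_\fl/\N\fl=O(1)$ and $\sum_{\N\fl\le z}y_\fl^2/\N\fl\ge\log\log z+O(1)$.
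\end{proof}

\begin{lemma}\label{lem:wilton}
Let $S$ be a finite set of primes, $\xi$ a character of the additive group $\cO$, and $t>0$. Then
\[
\sum_{k\in\cO,\ (k,S)=1}b(k)W_0(|k|/t)\xi(k)\ll2^{|S|}.
\]
\end{lemma}
\begin{proof}
The Kirillov model of $\pi_\infty$ contains $C_c^\infty(\CC^\times)$ \cite{JS}. Take $W'(z)=W_0(|z|)$ in \eqref{eq:fourier}, with $x\in\CC$ and $y=1/t$ at the infinite place. Cusp forms are bounded, and every $\xi$ is of the form $k\mapsto\psi_\infty(kx)$. This proves the case $S=\emptyset$. The characteristic function of $\fl\nmid k$ is $1$ minus the mean of the characters of $\cO/\fl$, so each prime of $S$ costs a factor $2$.
\end{proof}

\section{Mazur--Tate elements and $p$-adic $L$-functions}
\subsection{Modular symbols}
For $g\in\GL_2(\bA_f)$ put $m(g):=\int_0^\infty\phi(\bd(t)g)\,dt/t$, where $t$ is placed at infinity. The following is well known (cf.\ \cite{CW}, \cite{Wi}).

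\begin{proposition}
There is $\Omega\in\CC^\times$ such that $m(g)\in\Omega\ZZ$ for all $g$.
\end{proposition}
\begin{proof}
We recall the argument. Let $X$ be the arithmetic threefold of level $\fN$, compactified by its finite set $C$ of cusps. The $1$-form attached to $\pi$ is closed and rapidly decreasing, so it defines a Hecke eigenclass in $H^1(X,C;\CC)$. Up to a fixed factor, $m(g)$ is the value of this class on a path between two cusps. Cuspidal eigenvalues do not occur in the boundary, so the eigenspace is a line by the Eichler--Shimura isomorphism and multiplicity one \cite{Har}. This line is defined over $\QQ$, and $H_1(X,C;\ZZ)$ is finitely generated.
\end{proof}

Fix such an $\Omega$. Another choice affects only finitely many $p$. Fix also integral ideals $\fc_1,\dots,\fc_h$ representing the class group. From now on $p=\fp\bar\fp$ is a split prime not dividing $6h\,\N(\fN\fc_1\cdots\fc_h)$. We identify $K_\fp$ with $\Qp$. We write $\mmu\subset\Zp^\times$ for the group of $(p-1)$-st roots of unity, and $\varpi_\fq$ for the idele which is $p$ at $\fq\mid p$ and $1$ elsewhere.

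For $n\ge1$ let $\Gamma_n$ be the maximal $p$-quotient of the ray class group $\Cl(\fp^n)$. The inclusion $\Zp^\times\subset K_\fp^\times$ identifies $\Gamma_n$ with $(\ZZ/p^n\ZZ)^\times/\mmu$, and $\Gamma_\fp=\varprojlim\Gamma_n$. For $n\ge0$ the function
\[
\theta_n(y):=\Omega^{-1}m\bigl(\bd(y)\mat{p^n}101_\fp\bigr),\qquad y\in\bA_f^\times,
\]
is invariant under $K^\times$ and under the unit ideles which are $\equiv1\bmod\fp^n$. It is thus a function on $\Cl(\fp^n)$.

\begin{definition}
The \emph{Mazur--Tate element} $\Theta_n:\Gamma_n\to\ZZ$ is obtained by summing $\theta_n$ over the fibres of $\Cl(\fp^n)\to\Gamma_n$.
\end{definition}

For $\fq\mid p$ the Hecke relation reads
\begin{equation}\label{eq:hecke}
\sum_{j=0}^{p-1}m\bigl(g\mat pj01_\fq\bigr)+m\bigl(g\mat100p_\fq\bigr)=a(\fq)m(g).
\end{equation}
For $n\ge1$ it gives
\begin{equation}\label{eq:three-term}
\sum_{y'\in\Cl(\fp^{n+1}),\ y'\mapsto y}\theta_{n+1}(y')=a(\fp)\theta_n(y)-\theta_{n-1}(y).
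\end{equation}

\subsection{The $p$-adic $L$-functions}\label{sec:padic-L}
Let $\Sigma=\{\fp\}$ or $\{\fp,\bar\fp\}$. Assume that each $\fq\in\Sigma$ is ordinary, i.e., $p\nmid a(\fq)$, and let $\alpha_\fq\in\Zp^\times$ be the unit root of $x^2-a(\fq)x+p$. Define $m_\Sigma$ by applying to $\Omega^{-1}m$, for each $\fq\in\Sigma$, the operator which sends $m'$ to $g\mapsto m'(g)-\alpha_\fq^{-1}m'(g\mat100p_\fq)$. By \eqref{eq:hecke}
\begin{equation}\label{eq:Up}
\sum_{j=0}^{p-1}m_\Sigma\bigl(g\mat pj01_\fq\bigr)=\alpha_\fq m_\Sigma(g)\qquad(\fq\in\Sigma).
\end{equation}
Hence there is a $\Zp$-valued measure whose value on the ray class of $y$ modulo $\prod_{\fq\in\Sigma}\fq^{n_\fq}$, with all $n_\fq\ge1$, is
\[
\prod_{\fq\in\Sigma}\alpha_\fq^{-n_\fq}\cdot m_\Sigma\Bigl(\bd(y)\prod_{\fq\in\Sigma}\mat{p^{n_\fq}}101_\fq\Bigr).
\]

\begin{definition}
For $\Sigma=\{\fp\}$ we let $L_\fp\in\Zp[[\Gamma_\fp]]$ be the push-forward of this measure to $\Gamma_\fp$. For $\Sigma=\{\fp,\bar\fp\}$ we let $L_p\in\Zp[[\Gamma_K]]$ be its push-forward to $\Gamma_K$.
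\end{definition}

Up to normalization these are the trivial tame components of the usual $p$-adic $L$-functions of Bianchi forms (see \cite{Ha}, \cite{Wi}). The value of $L_\fp$ at a character $\chi$ of conductor $\fp^n\ne\cO$ is a Gauss sum times $\alpha_\fp^{-n}L(\frac12,\pi\otimes\chi)/\Omega$, up to a root of unity.

If $p\mid a(\fp)$, then $a(\fp)=0$ by \eqref{eq:ramanujan}. The relation \eqref{eq:three-term} then defines the signed $L$-functions $L_\fp^\pm\in\Zp[[\Gamma_\fp]]$ in the manner of Pollack \cite{Po}; the formal construction is recalled in \cite[\S3.3]{PT}. We only need that $\Theta_n$, viewed in $\Zp[\Gamma_n]$, is a multiple of the image of $L_\fp^+$ for one parity of $n$, and of $L_\fp^-$ for the other.

\begin{lemma}\label{lem:criterion}
Let $\fp$ be ordinary.
\begin{enumerate}[\rm(i)]
\item If $\Theta_n$ is not constant modulo $p$, then $\mu(L_\fp)=0$ and $\lambda(L_\fp)<p^{n-1}$.
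\item If $\bar\fp$ is ordinary as well and $\mu(L_\fp)=0$, then $\mu(L_p)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
If the conclusion of (i) fails, $L_\fp$ maps to zero in $\Fp[\Gamma_j]$ for all $j\le n$. For $j\ge2$ this image has the coefficients $\alpha_\fp^{-j}(\Theta_j-\alpha_\fp^{-1}\Theta_{j-1})$. So $\Theta_n\equiv\alpha_\fp^{1-n}\Theta_1$, which is constant because $\Gamma_1$ is trivial.

For (ii), sum the measure over the fibres of $\Cl(\fp^n\bar\fp)\to\Cl(\fp^n)$. This gives the terms $j\ne0$ in \eqref{eq:Up} for $\fq=\bar\fp$. It follows that $L_p$ maps to
\[
(1-\alpha_{\bar\fp}^{-1}\sigma)(1-\alpha_{\bar\fp}^{-1}\sigma^{-1})L_\fp\in\Zp[[\Gamma_\fp]],
\]
where $\sigma$ is the image of $\varpi_{\bar\fp}$. A generator of $\bar\fp^h$ is not a root of unity, so $\sigma\ne1$. Thus all three factors are non-zero in the domain $\Fp[[\Gamma_\fp]]$.
\end{proof}

\subsection{Expansion in Gauss periods}
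Let $n\ge2$ and $q:=p^n$. For $x\in\Zp$ put
\[
e_q(x):=\psi_\fp(x/q),\qquad G(x):=\sum_{\eta\in\mmu}e_q(\eta x).
\]
For a fractional ideal $\fn$ let $\ang\fn\in\Qp^\times/\mmu$ be the unique element whose $h$-th power is the class of a generator of $\fn^h$. This defines a homomorphism, which sends a principal ideal to the class of its generators.

\begin{definition}
For $a\in(\ZZ/q\ZZ)^\times$ let $F(a)$ be the sum of $m(\bd(y)\bn(1/q)_\fp)$ over all $y\in\Cl(\fp^n)$ which have the same image in $\Gamma_n$ as $a$.
\end{definition}

As $\mat q101=\bd(q)\bn(1/q)$, the function $F/\Omega$ is a translate of $\Theta_n$.

\begin{proposition}\label{prop:expansion}
There is a function $V$, depending only on $\pi$, with $V(x)=1+O(x^{1/2})$ and $V(x)\ll\exp(-c_3\sqrt x)$ for some $c_3>0$, and there is $a_0\in(\ZZ/q\ZZ)^\times$, such that for all $Z>0$
\[
F(a)=A_Z(a)\pm A_{1/Z}(a_0/a),\qquad A_Z(a):=\sum_\fn b(\fn)V\Bigl(\frac{\N\fn}{qZ}\Bigr)G(\ang\fn a).
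\]
\end{proposition}
\begin{proof}
Put $\Phi(y):=\phi(\bd(y)\bn(1/q)_\fp)$ for $y\in\bA^\times$, and let $w:=\mat0110\in\GL_2(K)$. Then $\Phi(y)=\phi(\bd(y^{-1})w\,\bn(1/q)_\fp)$. Choose a finite idele $y_\fN$ with ideal $\fN$, equal to $1$ outside $\fN$. At $\fl\mid\fN$ the matrix $w$ is, modulo the centre, $\bd(y_{\fN,\fl})$ times the Atkin--Lehner element. At $\fp$ one has
\[
w\,\bn(1/q)=q^{-1}\bd(q^2)\bn(1/q)\mat{-1}0q1.
\]
Therefore $\Phi(y)=\pm\Phi(y_\fN\varpi_\fp^{2n}y^{-1})$. We split the integral $\int_0^\infty\Phi(yt)\,dt/t$ at the point where the idele norm of $yt$ is $(qZ\sqrt{\N\fN})^{-1}$. The functional equation turns the lower part into the upper part for $y_\fN\varpi_\fp^{2n}y^{-1}$ and $1/Z$. By \eqref{eq:fourier} the upper part is
\[
\sum_{k\in K^\times}b(k(y))\,V\Bigl(\frac{\N(k(y))}{qZ}\Bigr)\psi_\fp(ky_\fp/q),\qquad V(x):=\int_{\sqrt x\,\N\fN^{-1/4}}^\infty W(t)\frac{dt}t .
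\]
Let $y_i$ be a finite idele with ideal $\fc_i^{-1}$, whose $\fp$-component represents $\ang{\fc_i}^{-1}$. Then $y_i^h$, and hence $y_i$, is trivial in $\Gamma_n$. So the fibre over $a$ consists of the classes $y_i\cdot(\eta a)_\fp$ with $1\le i\le h$ and $\eta\in\mmu/\cO^\times$. Summing the upper parts over this fibre gives $A_Z(a)$.
\end{proof}

\section{Algebraic numbers close to $p$-adic roots of unity}
\subsection{The choice of the level}\label{sec:level}
For the rest of the paper $p$ is sufficiently large. We put $\rho:=5000$, $\delta:=1/\rho$ and $n_0:=\lfloor p^{1-5\delta}/\log p\rfloor$, and we let $n$ be $n_0$ or $n_0+1$. With $q=p^n$ as before, set
\[
L:=\log q\asymp p^{1-5\delta},\qquad H:=p^{1-6\delta},\qquad M:=\lfloor p^{1-7\delta}\rfloor,\qquad H_1:=p^{1-10\delta}.
\]
We write $\EE$ for the mean over $a\in\ZZ/q\ZZ$, $\|\cdot\|_r$ for the associated $L^r$-norm, and $\EE^*$ for the mean over the units. For non-negative functions one has $\EE^*\le2\EE$.

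\subsection{Multiplicative relations}
Fix an embedding $\overline\QQ\subset\overline\QQ_p$ inducing $\fp$, and let $v$ be the valuation with $v(p)=1$. Let $\hgt$ be the absolute logarithmic Weil height. Liouville's inequality says that
\begin{equation}\label{eq:liouville}
|v(z)|\log p\le[\QQ(z):\QQ]\hgt(z)\qquad(z\in\overline\QQ^\times).
\end{equation}

\begin{definition}
For a number field $K'$ and $0<\gamma\le1$ let $R_{K',\gamma}$ be the group of all $r\in K'^\times$ with $v(r-\eta)\ge\gamma n$ for some $\eta\in\mmu$. We write $\omega(r):=\eta$, and $R_{K',\gamma}(t)$ for the subset of elements of height $\le t$.
\end{definition}

Note that $\omega$ is a homomorphism.

\begin{proposition}\label{prop:rank}
Fix $D$ and $\gamma$, let $[K':\QQ]\le D$, and put $R=R_{K',\gamma}$. For large $p$ the following holds, uniformly in $K'$.
\begin{enumerate}[\rm(i)]
\item The set $R(3H)$ generates a group of rank at most $\rho$.
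\item One has $|R(t)|\ll(1+t)^\rho$ for $t\le3H$, and $|R(3H)|\ll|R(H)|$.
\item One has $|R(H_1)|\ll L$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $c:=\gamma/(3D)$. Applying \eqref{eq:liouville} to $r/r'-1$ shows that $\omega$ is injective on $R(cL)$. Hence $|R(cL)|<p$.

(i) Suppose that $R(3H)$ contains $\rho+1$ independent elements. Their products with exponents between $0$ and $cL/(3(\rho+1)H)$ are distinct and lie in $R(cL)$. There are $\gg p^{\delta(\rho+1)}=p^{1+\delta}$ of them, which is impossible.

(ii) The height extends to a norm on the real span of $R(3H)$ in $K'^\times\otimes\RR$, which has dimension at most $\rho$. A ball of radius $t$ is covered by at most $(1+2t/s)^\rho$ balls of radius $s$, and each of these receives at most $|R(2s)|$ elements of $R$. Take $s=1/2$ and use Northcott's theorem for the first bound. Take $s=H/2$ for the second.

(iii) If $R(H_1)$ consists of roots of unity, its size is bounded. Otherwise some power $s$ of one of its elements satisfies $2H_1<\hgt(s)\le3H_1$. The sets $s^iR(H_1)$ with $0\le i\le cL/(3H_1)-1$ are disjoint and lie in $R(cL)$. So $|R(H_1)|\ll pH_1/L\ll L$.
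\end{proof}

From now on $R$ without subscripts means $R_{K,1/2}$.

\begin{lemma}\label{lem:ratio}
Let $t\le H$, $\eta\in\mmu$ and $0\ne(k,k')\in\cO^2$. If $|k|,|k'|\le e^t$ and $k\equiv\eta k'\bmod\fp^n$, then $\eta\in\omega(R(t))$.
\end{lemma}
\begin{proof}
A non-zero element of $\cO$ of absolute value $\le e^H$ has valuation at most $2H/\log p<n/2$. So $k$ and $k'$ are both non-zero, and $v(k/k'-\eta)\ge n/2$. Finally $\hgt(k/k')\le t$.
\end{proof}

\subsection{Linear relations}
\begin{proposition}\label{prop:linear}
Fix $C>0$ and let $x\in\mmu$. The number of $\eta\in\mmu$ with $v(\eta-\alpha-\beta x)\ge n/2$ for some $\alpha,\beta\in K$ of height $\le C\log p$ is $\ll p^\varepsilon$, uniformly in $x$.
\end{proposition}
\begin{proof}
For each such $\eta$ choose a polynomial $\ell_\eta=\alpha+\beta X$ as in the statement. Fix an integer $j>2/\varepsilon$. We distinguish two cases.

Assume first that $\eta_1\cdots\eta_j=\eta_1'\cdots\eta_j'$ always implies $\prod\ell_{\eta_i}=\prod\ell_{\eta_i'}$. Let $s$ be the number of proportionality classes among the $\ell_\eta$. Unique factorization in $K[X]$ gives $\binom sj<p$, so $s\ll p^{1/j}$. If $\ell_{\eta'}=r\ell_\eta$, then $r\in R$ has height $O(\log p)$ and $\omega(r)=\eta'/\eta$. By Proposition \ref{prop:rank}(ii) each class accounts for $\ll(\log p)^\rho$ values of $\eta$, and the claim follows.

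Otherwise there is a non-zero polynomial $P=\prod\ell_{\eta_i}-\prod\ell_{\eta_i'}$ with $v(P(x))\ge n/2$. Its degree is at most $j$. Its non-zero coefficients have height $O(\log p)$, hence valuation $O(1)$. So $P$ has a root $\xi$ with $v(x-\xi)\ge n/(2j)-O(1)$, and one has $\hgt(\xi)\ll\log p$ and $[K(\xi):\QQ]\le2j$. For every $\eta$ under consideration, $\ell_\eta(\xi)$ is then an element of $R_{K(\xi),1/(3j)}$ of height $O(\log p)$ with $\omega(\ell_\eta(\xi))=\eta$. By Proposition \ref{prop:rank}(ii) there are $\ll(\log p)^\rho$ such elements.
\end{proof}

\section{The second moment}
\subsection{The congruence lattices}
Fix one of the ideals $\fc=\fc_i$ and put $f(k):=|\lambda(k\fc^{-1})|$ for $k\in\cO\setminus\{0\}$. Then $f\le\tau$, and $\sum_{k\in B_X}f(k)^2\ll X$ by Lemma \ref{lem:sums}(i).

\begin{definition}
For $\eta\in\mmu$ let $\Lambda_\eta:=\{(k,k')\in\cO^2\mid k\equiv\eta k'\bmod\fp^n\}$. Let $\nu(\eta)$ be the minimum of $\max(\N k,\N k')$ on $\Lambda_\eta\setminus\{0\}$, and put
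\[
\sigma_\eta(X,X'):=(XX')^{-1/2}\sum_{(k,k')\in\Lambda_\eta\cap(B_X\times B_{X'})}f(k)f(k').
\]
\end{definition}

The lattice $\Lambda_\eta\subset\CC^2$ has covolume $\asymp q$ and is stable under $\cO$. By Minkowski's second theorem its successive minima therefore satisfy
\begin{equation}\label{eq:minima}
s_1\asymp s_2\asymp\nu(\eta)^{1/2},\qquad s_3\asymp s_4\asymp(q/\nu(\eta))^{1/2}.
\end{equation}

\begin{lemma}\label{lem:easy}
\begin{enumerate}[\rm(i)]
\item One has $\sigma_\eta(X,X)\ll1+X/q$.
\item If $\nu(\eta)\ge p^{40}$ and $X,X'\le q/p^{40}$, then $\sigma_\eta(X,X')\ll p^{-6}$.
\end{enumerate}
\end{lemma}
\begin{proof}
A class modulo $\fp^n$ meets $B_X$ in $\ll1+X/q$ points, so (i) follows from Cauchy--Schwarz.

In (ii) we may assume by symmetry that $X\ge X'$, and also that $\nu(\eta)\le4X$, since otherwise the sum is empty. By \eqref{eq:minima} the number of terms is $\ll X/\nu(\eta)+X^2/q\ll Xp^{-40}$. Each of $k$ and $k'$ determines the other. By Lemma \ref{lem:sums}(ii), the sum of $f(k)^2/X$ over the $k$ which occur is $\ll p^{-20}p^8$. Cauchy--Schwarz gives the claim.
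\end{proof}

\subsection{The range near the modulus}
\begin{proposition}\label{prop:middle}
If $\nu(\eta)\ge e^{H_1}$ and $q/p^{40}\le X\le q^2$, then $\sigma_\eta(X,X)\ll(1+X/q)p^{-5\delta}$.
\end{proposition}
\begin{proof}
Let $\cP:=\Lambda_\eta\cap(B_X\times B_X)$. By \eqref{eq:minima} one has $s_4/\sqrt X\ll p^{20}e^{-H_1/2}$, so $|\cP|\asymp X^2/q$. If $\fe$ is prime to $\fp$, the map $\Lambda_\eta\to(\cO/\fe)^2$ is onto, and its kernel contains $\N\fe\cdot\Lambda_\eta$. Counting lattice points in a product of two annuli gives the following.
\begin{itemize}
\item[$(*)$] If $\fp\nmid\fe$ and $\N\fe\le e^{H_1/100}$, then $\cP$ is equidistributed in $(\cO/\fe)^2$ with relative error $O(e^{-H_1/4})$.
\end{itemize}
Write $\EE_\cP$ for the mean over $\cP$. As in Lemma \ref{lem:easy}(i) one also has:
\begin{itemize}
\item[$(**)$] For a non-negative function of $k$ alone, or of $k'$ alone, $\EE_\cP$ is $\ll1+q/X$ times the mean over $B_X$.
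\end{itemize}

Put $J:=\lceil(\log p)^2\rceil$ and $z:=\exp(H_1/(200J))$. Let $\cQ$ be the set of primes $\fl\nmid\fp\fc$ of norm $\le z$. Let $f_1(k)$ be the product of $|\lambda(\fl)|$ over the $\fl\in\cQ$ which divide $k$ exactly once. Let $f_2(k)$ be the product of $e+1$ over all other prime powers $\fl^e\,\|\,k$. Then $f\le f_1f_2$.

The function $f_2^6$ is the convolution of $1$ with a non-negative multiplicative function, whose value at a prime is $0$ on $\cQ$ and $63$ elsewhere. Its mean over $B_X$ is therefore $\ll(\log X/\log z)^{63}\ll p^{315\delta+\varepsilon}$. H\"older's inequality and $(**)$ give
\begin{equation}\label{eq:hoelder}
\EE_\cP f(k)f(k')\ll(1+q/X)^{1/3}p^{105\delta+\varepsilon}\bigl(\EE_\cP(f_1(k)f_1(k'))^{3/2}\bigr)^{2/3}.
\end{equation}

Write $(f_1(k)f_1(k'))^{3/2}=\prod_{\fl\in\cQ}(1+\gamma_\fl)$. Here $\gamma_\fl$ depends only on $(k,k')\bmod\fl^2$, vanishes unless $\fl\mid kk'$, and satisfies $|\gamma_\fl|\le8$. We expand the product over the subsets of $\cQ$, and compare $\EE_\cP$ with the mean $\EE_0$ in which $k$ and $k'$ are uniformly distributed modulo $\prod_{\fl\in\cQ}\fl^2$ and independent.

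There are $\ll z^{J}\le e^{H_1/100}$ subsets with at most $J$ elements. By $(*)$ the two means of the corresponding terms differ in total by $\ll8^Je^{H_1/100-H_1/4}$. The remaining terms have absolute sum at most
\[
2^{-J}\prod_{\fl\in\cQ}(1+2|\gamma_\fl|)\le2^{-J}\tau(k)^5\tau(k')^5.
\]
The mean $\EE_\cP$ of the right hand side is $\ll2^{-J}p^{O(1)}$, by Cauchy--Schwarz and $(**)$. The mean $\EE_0$ of the left hand side is at most $2^{-J}\prod_{\fl\in\cQ}(1+32/\N\fl)\ll2^{-J}p^{32}$. All these errors are $O(1/p)$. Hence Lemma \ref{lem:sums}(iv) gives
\[
\EE_\cP(f_1(k)f_1(k'))^{3/2}=\prod_{\fl\in\cQ}\Bigl(1+(|\lambda(\fl)|^{3/2}-1)\frac{\N\fl-1}{\N\fl^2}\Bigr)^2+O(1/p)\ll(\log z)^{-1/18}.
\]
Inserting this in \eqref{eq:hoelder} and multiplying by $|\cP|/X$ yields
\[
\sigma_\eta(X,X)\ll\frac Xq\Bigl(1+\frac qX\Bigr)^{1/3}p^{105\delta-(1-10\delta)/27+\varepsilon}.
\]
As $105\delta-(1-10\delta)/27<-0.015<-5\delta$, the proposition follows.
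\end{proof}

\subsection{The mean square of the Mazur--Tate element}
\begin{theorem}[Second moment]\label{thm:second}
One has $\EE^*|F|^2\ll p^{1+\varepsilon}L$.
\end{theorem}
\begin{proof}
Take $Z=1$ in Proposition \ref{prop:expansion}, split $A_1$ according to ideal classes, and rescale $a$ by a unit. It then suffices to bound $\|\sum_{k\in\cO\setminus\{0\}}u(k)G(ka)\|_2^2$ for real coefficients
\[
u(k)\ll f(k)\,\N k^{-1/2}\exp(-c_4\sqrt{\N k/q}),
\]
with some $c_4>0$. For any set $I$ of indices, orthogonality gives
\begin{equation}\label{eq:orth}
\Bigl\|\sum_{k\in I}u(k)G(ka)\Bigr\|_2^2=(p-1)\sum_{\eta\in\mmu}\ \sum_{(k,k')\in\Lambda_\eta\cap I^2}u(k)u(k').
\end{equation}
Let $X$ run through the powers of $4$.

First let $I$ be the union of the $B_X$ with $X\le q/p^{40}$. On $\Lambda_\eta\cap I^2$ each coordinate determines the other, so the inner sum is at most $\sum_{k\in I}u(k)^2\ll L$ in absolute value. We use this for the $\eta$ with $\nu(\eta)<p^{40}$. Their number is $\ll(\log p)^\rho$, by Lemma \ref{lem:ratio} and Proposition \ref{prop:rank}(ii). The other $\eta$ contribute $\ll pL^2p^{-6}$ to the double sum, by Lemma \ref{lem:easy}(ii). So \eqref{eq:orth} is $\ll p^{1+\varepsilon}L$.

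Next let $I=B_X$ with $q/p^{40}<X\le q^2$. By Lemma \ref{lem:ratio} and Proposition \ref{prop:rank}(iii) there are $\ll L$ elements $\eta$ with $\nu(\eta)<e^{H_1}$. For these we use Lemma \ref{lem:easy}(i), and for the others Proposition \ref{prop:middle}. As $p^{1-5\delta}\ll L$, we find that \eqref{eq:orth} is
\[
\ll pL(1+X/q)\exp(-2c_4\sqrt{X/q}).
\]
The sum of the square roots of these bounds is $\ll(pL)^{1/2}\log p$.

Finally, the terms with $\N k>q^2$ contribute $O(1)$ pointwise. The triangle inequality completes the proof.
\end{proof}

\section{The test function}
\subsection{Definition of the test function}
Choose a subset $\cZ\subset\mmu$, maximal with the property that $\zeta'/\zeta\notin\omega(R(3H))$ for all distinct $\zeta,\zeta'\in\cZ$. We call the sets
\[
C_\zeta:=\zeta\,\omega(R(H)),\qquad\zeta\in\cZ,
\]
the \emph{clusters}. By construction
\begin{equation}\label{eq:separated}
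\eta'/\eta\notin\omega(R(H))\qquad\text{if $\eta\in C_\zeta$, $\eta'\in C_{\zeta'}$ and $\zeta\ne\zeta'$.}
\end{equation}
In particular the clusters are disjoint. Each has $|R(H)|$ elements, and $|\cZ|\,|R(3H)|\ge p-1$ by maximality. So Proposition \ref{prop:rank}(ii) gives
\begin{equation}\label{eq:many}
\sum_{\zeta\in\cZ}|C_\zeta|\gg p.
\end{equation}

By Proposition \ref{prop:rank}(i) the divisors of the elements of $R(H)$ span a vector space of dimension at most $\rho$. Hence there is a set $S_1$ of at most $\rho$ primes, such that an element of $R(H)$ is determined up to a unit by its valuations at $S_1$. Let $S_0$ be the set of primes of norm $\le Y$, where the constant $Y\ge2$ will be chosen in Theorem \ref{thm:correlation}. Put $S:=S_0\cup S_1\cup\{\fp\}$.

\begin{definition}
For $M\le j\le2M$ let
\[
g_j(a):=\sum_{k\in\cO,\ (k,S)=1}b(k)W_0(|k|/8^j)e_q(ka),\qquad g(a):=\sum_{j=M}^{2M}g_j(a)=:\sum_kc(k)e_q(ka).
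\]
The \emph{test function} is $T:=\sum_{\zeta\in\cZ}T_\zeta$, where $T_\zeta(a):=\sum_{\eta\in C_\zeta}g(\eta a)$.
\end{definition}

The coefficients $c(k)$ are real and even in $k$, so all these functions are real. They vanish unless $\N k\le e^{10M}$, and
\begin{equation}\label{eq:c-bounds}
\sum_k|c(k)|\ll e^{10M},\qquad\sum_kc(k)^2\ll M.
\end{equation}
As the frequencies are prime to $\fp$ and $n\ge2$, one has $\EE^*T=0$.

\subsection{Correlation with the Mazur--Tate element}
We first remove the Euler factors at $S_0$. Let $\beta(\fd)$ be the coefficients of the finite Dirichlet series $\prod_{\fl\in S_0}(\sum_eb(\fl^e)\N\fl^{-es})^{-1}$, and put
\[
F^\flat(a):=\sum_\fd\beta(\fd)F(\ang\fd a).
\]
The convolution $b^\flat:=\beta*b$ equals $b$ on ideals prime to $S_0$ and vanishes on all others. For $k\in\cO$ prime to $\fp$ let
\[
\kappa(\fn,k):=\EE^*\bigl(G(\ang\fn a)e_q(-ka)\bigr).
\]
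This is $1$ if $\ang\fn\in k\mmu\bmod q$, it is $-1/(p-1)$ if this holds only modulo $q/p$, and it is $0$ otherwise.

\begin{lemma}\label{lem:first}
Fix $Y$. For $k\in\cO$ prime to $\fp$ with $\N k\le e^{10M}$ one has
\[
\EE^*\bigl(F^\flat(a)e_q(-ka)\bigr)=\sum_{\N\fn\le e^{100M}}b^\flat(\fn)\kappa(\fn,k)+O(e^{-20M}).
\]
\end{lemma}
\begin{proof}
Apply Proposition \ref{prop:expansion} with $Z=q^{1/2}$. The terms $A_{1/Z}$ lead to Kloosterman sums modulo $q$ in which one argument is a unit, and these are at most $2\sqrt q$ in absolute value. As $b(\fn)\ll\N\fn^{-2/5}$, they contribute $\ll pq^{-1/2}q^{3/10}$. The terms $A_Z$ give
\[
\sum_\fn\kappa(\fn,k)\sum_{\fd\mid\fn}\beta(\fd)b(\fn/\fd)V(\N(\fn/\fd)q^{-3/2}).
\]
For $\N\fn\le e^{100M}$ we may replace $V$ by $1$, with total error $O(q^{-1/2})$. The range $\N\fn>q^{8/5}$ contributes $O(1/q)$. In between, the number of $\fn$ of norm $\le X$ with $\kappa(\fn,k)\ne0$ is $\ll p(1+pX/q)$. Indeed, if $\fn=k'\fc_i^{-1}$, then $k'$ lies in one of $p-1$ classes modulo $\fp^{n-1}$. So this range contributes $\ll pe^{-40M}+p^2q^{-1/25}$. As $M=o(L)$, all errors are $O(e^{-20M})$.
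\end{proof}

\begin{theorem}[Correlation]\label{thm:correlation}
There is a constant $Y$, depending only on $\pi$, such that $\EE^*(F^\flat T)\gg pM$ for all large $p$.
\end{theorem}
\begin{proof}
In this proof the implied constants do not depend on $Y$, and $p$ is large in terms of $Y$. As $F^\flat$ is invariant under $\mmu$, it suffices by \eqref{eq:many} to bound $\EE^*(F^\flat g)$ from below. By Lemma \ref{lem:first} and \eqref{eq:c-bounds}
\[
\EE^*(F^\flat g)=\sum_kc(k)\sum_{\N\fn\le e^{100M}}b^\flat(\fn)\kappa(\fn,k)+o(1).
\]
The terms $\fn=(k)$ give $\sum_kc(k)b(k)$. The set $S\setminus S_0$ consists of at most $\rho+1$ primes, all of norm $>Y$. By Lemma \ref{lem:sums}(iii) and (i) this sum is therefore at least
\[
M\bigl(c_5(\log Y)^{-4}-O(Y^{-2/3})\bigr),\qquad c_5>0.
\]

In any other non-zero term write $\fn=k\fr$ and $\fr=\fu/\fv$, with $\fu,\fv$ integral and coprime. Put $\|\fr\|:=\log\N(\fu\fv)$, which defines a norm on the real vector space of divisors. For fixed $\fr$ and $j$ one has $(k)=\fv\fm$ and $\fn=\fu\fm$, with $\N\fm$ in an interval $[X,4X]$. By Cauchy--Schwarz and Lemma \ref{lem:sums}(i), the terms belonging to $\fr$ thus contribute $\ll Me^{-\|\fr\|/3}$.

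The ideals $\fr\ne\cO$ which occur are prime to $S_0$ and $\fp$. They satisfy $\|\fr\|\le110M$ and $\ang\fr\equiv1\bmod q/p$. So $\fr^h$ is generated by an element of $R(H)$, and all these $\fr$ lie in a space of dimension at most $\rho$. They have distance $>\log Y$ from the origin and from each other. Hence at most $(2i+3)^\rho$ of them satisfy $\|\fr\|\le(i+1)\log Y$, and their total contribution is
\[
\ll M\sum_{i\ge1}(2i+3)^\rho Y^{-i/3}\ll MY^{-1/3}.
\]
For $Y$ large enough the terms $\fn=(k)$ dominate.
\end{proof}

From now on $Y$ is fixed, so that $|S|\ll1$.

\subsection{The fourth moment on one cluster}
We use a standard martingale type inequality.

\begin{lemma}\label{lem:type2}
Let $\varphi_1,\dots,\varphi_s$ be real functions with $\EE(\varphi_i\varphi_{i_1}\varphi_{i_2}\varphi_{i_3})=0$ whenever $i>i_1,i_2,i_3$. Then $\|\sum_i\varphi_i\|_4^2\le4\sum_i\|\varphi_i\|_4^2$.
\end{lemma}
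\begin{proof}
Let $\varphi:=\sum_{i<s}\varphi_i$, $x:=\|\varphi\|_4$ and $y:=\|\varphi_s\|_4$. As $\EE(\varphi^3\varphi_s)=0$, H\"older's inequality gives
\[
\EE(\varphi+\varphi_s)^4\le x^4+6x^2y^2+4xy^3+y^4\le(x^2+4y^2)^2 .
\]
The lemma follows by induction.
\end{proof}

\begin{proposition}\label{prop:cluster}
One has $\|T_\zeta\|_4^2\ll|C_\zeta|M$.
\end{proposition}
\begin{proof}
Let $r_1,\dots,r_4\in R(H)$ and let $k_1,\dots,k_4$ lie in the support of $c$. Then
\begin{equation}\label{eq:lift}
\sum_i\omega(r_i)k_i\equiv0\bmod q\quad\Longrightarrow\quad\sum_ir_ik_i=0.
\end{equation}
Indeed, the second sum has valuation $\ge n/2$ and height $O(H)=o(L)$, so \eqref{eq:liouville} applies.

A frequency of $g_j$ is larger in absolute value than any sum of three frequencies of $g_M,\dots,g_{j-1}$. By \eqref{eq:lift} with all $r_i=1$, Lemma \ref{lem:type2} applies to the $g_j$. They are bounded by Lemma \ref{lem:wilton}, so $\|g\|_4^2\ll M$.

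Now let $\fl\in S_1$, and group the terms of $T_\zeta=\sum_{r\in R(H)}g(\zeta\omega(r)a)$ according to the valuation of $r$ at $\fl$, in decreasing order. The $k_i$ are prime to $\fl$, so $\sum r_ik_i\ne0$ if one $r_i$ has smaller valuation than the three others. By \eqref{eq:lift}, Lemma \ref{lem:type2} applies again. Repeat this inside each group with the remaining primes of $S_1$. At the end each group has at most $|\cO^\times|\le6$ terms. Hence $\|T_\zeta\|_4^2\le36\cdot4^\rho|C_\zeta|\,\|g\|_4^2$.
\end{proof}

\subsection{The fourth moment across clusters}
\begin{proposition}\label{prop:across}
Let $\eta_1,\dots,\eta_4$ lie in four different clusters, and put $I:=\EE\prod_ig(\eta_ia)$. Then $I\ll M^2$. Moreover, $|I|\le p^{-4}$ for all but $O(p^{2+\varepsilon})$ of these quadruples.
\end{proposition}
\begin{proof}
Call $k\in\cO^4$ a \emph{relation} if $\sum_i\eta_ik_i\equiv0\bmod q$. The relations form an $\cO$-module. Let $\cK$ be the set of relations with all $c(k_i)\ne0$, and let $U\subset K^4$ be its $K$-span. Then $I=\sum_{k\in\cK}\prod_ic(k_i)$.

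We claim that the projection of $U$ to any two coordinates is injective. Otherwise choose a basis of $U$ in $\cK$ and apply Cramer's rule. This gives a non-zero relation in which these two coordinates vanish and the other two have absolute value $e^{O(M)}\le e^H$. By Lemma \ref{lem:ratio} this contradicts \eqref{eq:separated}.

For $i\ne j$ put $I_{ij}:=\sum_{k\in\cK}c(k_i)^2c(k_j)^2$. The claim and \eqref{eq:c-bounds} give $I_{ij}\ll M^2$. By Cauchy--Schwarz, $I^2\le I_{ij}I_{i'j'}$ whenever $\{i,j,i',j'\}=\{1,2,3,4\}$. This proves $I\ll M^2$.

Suppose now that $|I|>p^{-4}$. Then $I_{ij}\gg p^{-10}$ for all $i\ne j$. So there are a value of $k_i$ and a block $B_X$, with $X=64^l$ and $M\le l\le2M$, with the following property. The set $\cA$ of all $k_j\in B_X$ which occur in $\cK$ together with this $k_i$ satisfies $\sum_{k\in\cA}c(k)^2\gg p^{-12}$. By Lemma \ref{lem:sums}(ii) we get $|\cA|\gg Xp^{-40}$. Hence two distinct elements of $\cA$ are at distance $\ll p^{20}$. Subtracting the corresponding elements of $\cK$ gives a relation $u\in U$ with $u_i=0$ and $0<|u_j|\ll p^{20}$.

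Fix $i$. By the claim, the three relations so obtained for $j\ne i$ lie on one $K$-line, namely $\{u\in U\mid u_i=0\}$. A shortest non-zero relation on this line therefore satisfies $0<|u_j|\ll p^{20}$ for all $j\ne i$ simultaneously.

Put $x:=\eta_2/\eta_1$. For $i=4$ we obtain
\[
v\bigl(\eta_3/\eta_1+u_1/u_3+(u_2/u_3)x\bigr)\ge n-O(1),
\]
and $i=3$ gives a similar relation for $\eta_4/\eta_1$. By Proposition \ref{prop:linear} each pair $(\eta_1,\eta_2)$ leaves $\ll p^\varepsilon$ choices for $(\eta_3,\eta_4)$.
\end{proof}

To combine the two propositions we reduce to distinct indices by Newton's identities (compare \cite{GPRY}).

\begin{theorem}[Fourth moment]\label{thm:fourth}
One has $\EE\,T^4\ll p^{2+\varepsilon}M^2$.
\end{theorem}
\begin{proof}
Let $P_j:=\sum_\zeta T_\zeta^j$, and let $Q$ be the sum of $T_{\zeta_1}T_{\zeta_2}T_{\zeta_3}T_{\zeta_4}$ over all ordered quadruples of distinct elements of $\cZ$. Then
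\[
Q=T^4-6P_2T^2+3P_2^2+8P_3T-6P_4.
\]
As $|P_3|\le P_2^{3/2}$ and $P_4\le P_2^2$, this gives $T^4\le2Q+O(P_2^2)$ pointwise. Proposition \ref{prop:across} gives $\EE\,Q\ll p^{2+\varepsilon}M^2$. Proposition \ref{prop:cluster} gives $\EE\,P_2^2\le(\sum_\zeta\|T_\zeta\|_4^2)^2\ll p^2M^2$.
\end{proof}

\section{Vanishing of the $\mu$-invariants}
\subsection{The Mazur--Tate element modulo $p$}
\begin{theorem}\label{thm:nonconstant}
For all large split $p$ and for $n\in\{n_0,n_0+1\}$, the function $\Theta_n$ is not constant modulo $p$.
\end{theorem}
\begin{proof}
Otherwise $F$ takes its values in $F_0+p\Omega\ZZ$ for some $F_0\in\Omega\ZZ$ with $|F_0|\le p|\Omega|/2$. Wherever $F\ne F_0$ one has $|F|\ge p|\Omega|/2$. So $|F-F_0|\le2|F|$ everywhere, and by Theorem \ref{thm:second} the proportion of units $a$ with $F(a)\ne F_0$ is $\ll p^{\varepsilon-1}L$. The function
\[
\Psi(a):=\sum_\fd\beta(\fd)\bigl(F(\ang\fd a)-F_0\bigr)
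\]
is a fixed finite combination of translates of $F-F_0$. It is therefore supported on a proportion $\ll p^{\varepsilon-1}L$ of the units, and $\EE^*|\Psi|^2\ll p^{1+\varepsilon}L$.

On the other hand, $\Psi-F^\flat$ is constant and $\EE^*T=0$. So $\EE^*(\Psi T)\gg pM$ by Theorem \ref{thm:correlation}. Apply H\"older's inequality to $\Psi$, $T$ and the characteristic function of the support of $\Psi$, with exponents $2,4,4$. With Theorem \ref{thm:fourth} this gives
\[
(pM)^4\ll(p^{1+\varepsilon}L)^2\cdot p^{2+\varepsilon}M^2\cdot p^{\varepsilon-1}L,
\]
that is, $pM^2\ll p^{4\varepsilon}L^3$. But $pM^2\asymp p^{3-14\delta}$ and $L^3\asymp p^{3-15\delta}$. For $\varepsilon<\delta/4$ and large $p$ this is a contradiction.
\end{proof}

\subsection{The main result}
The Main Theorem is the following statement for the representation attached to $E$.

\begin{theorem}[Vanishing of the $\mu$-invariants]\label{thm:main}
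Let $\pi$ be as in Section \ref{sec:form}. For all but finitely many primes $p=\fp\bar\fp$ which split in $K$ the following holds.
\begin{enumerate}[\rm(1)]
\item If $p\nmid a(\fp)$, then $\mu(L_\fp)=0$ and $\lambda(L_\fp)<\exp(p^{0.999})$.
\item If $p\mid a(\fp)$, then $\mu(L_\fp^+)=\mu(L_\fp^-)=0$.
\item If $p\nmid a(\fp)a(\bar\fp)$, then $\mu(L_p)=0$. Moreover, for all but finitely many quotients $\Gamma\cong\Zp$ of $\Gamma_K$, the image of $L_p$ in $\Zp[[\Gamma]]$ has $\mu$-invariant zero.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) follows from Theorem \ref{thm:nonconstant} and Lemma \ref{lem:criterion}(i), since $p^{n_0}\le\exp(p^{0.999})$.

In (2), the elements $\Theta_{n_0}$ and $\Theta_{n_0+1}$ are non-zero modulo $p$. One is a multiple of the image of $L_\fp^+$, and the other of the image of $L_\fp^-$.

The first assertion of (3) follows from (1) and Lemma \ref{lem:criterion}(ii). The kernels of the maps $\Fp[[\Gamma_K]]\to\Fp[[\Gamma]]$ are pairwise distinct primes of height one in a factorial ring. Only finitely many of them contain the non-zero element $L_p\bmod p$.
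\end{proof}

\begin{remark}
The argument needs the kernel of $\Cl(\fp^n)\to\Gamma_n$ to have order $O(p)$, so that the coefficients of $\Theta_n$ are typically smaller than $p$. At an inert prime the corresponding kernel has order $\asymp p^2$, and for the cyclotomic extension it has order $\asymp p^{n+1}$. This is why these two cases are left open.
\end{remark}

\end{document}
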